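\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
\newcommand{\Cb}{\operatorname{Cb}}

\begin{document}

\title[Dynamical Mordell--Lang on K\"ahler manifolds]
{The dynamical Mordell--Lang conjecture for automorphisms of compact K\"ahler manifolds with nef anticanonical bundle}
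\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamical Mordell--Lang conjecture is proved for every automorphism of a compact K\"ahler manifold with nef anticanonical bundle, in all dimensions. This includes all compact K\"ahler manifolds with $c_1=0$. On an arbitrary compact K\"ahler manifold, a Zariski dense orbit is shown to meet each member of a covering family of proper subvarieties only finitely often.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an automorphism of a compact complex space $X$. We say that $(X,f)$ {\it satisfies DML} if, for every $x\in X$ and every closed analytic subset $Z\subset X$, the set
$$\{\,n\ge 0 \ ;\ f^n(x)\in Z\,\}$$
is the union of a finite set and finitely many arithmetic progressions. This is the assertion of the dynamical Mordell--Lang conjecture \cite{GT}; see \cite{Xi} for a survey.

For projective $X$ it is a theorem of Bell, Ghioca and Tucker \cite{BGT}, following Bell \cite{Bel}. They embed a field of definition of $(X,f,x,Z)$ in a $p$-adic field and interpolate the orbit. A non-algebraic K\"ahler manifold has no such field of definition, so this argument does not decide whether DML holds in the K\"ahler category. Our main result answers the question when $-K_X$ is nef.

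\begin{theorem}\label{ThA}
Let $X$ be a compact K\"ahler manifold with $-K_X$ nef, for instance with $c_1(X)=0$ in $H^2(X,\R)$. Then $(X,f)$ satisfies DML for every $f\in\Aut(X)$.
\end{theorem}

The next result needs no assumption on $K_X$. A {\it covering family} of $X$ is an irreducible compact family of cycles whose supports cover $X$ and whose general member is reduced, irreducible and of dimension less than $\dim X$.

\begin{theorem}\label{ThB}
Let $X$ be an irreducible reduced compact K\"ahler space and $f\in\Aut(X)$. Suppose that the forward orbit of $x\in X$ is Zariski dense. If $Z$ is any member of a covering family of $X$, then $f^n(x)\in Z$ for only finitely many $n\ge0$.
\end{theorem}

\begin{remark}\label{rThA}
\begin{itemize}
\item[(1)] We do not prove DML for all compact K\"ahler manifolds. By Theorem \ref{ThB}, what remains is the case of a subvariety which belongs to no covering family of the orbit closure. Theorem \ref{ThD} gives further cases, where $-K_X$ need not be nef.

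\item[(2)] Two recent preprints enter the proof of Theorem \ref{ThA}, each at one place. The structure theorem of \cite{MWWZ} takes us from $c_1(X)=0$ to nef $-K_X$. The semiampleness theorem of \cite{OAI} is used for non-projective hyperk\"ahler factors on which the automorphism has infinite order and zero entropy. The other theorems depend on neither.

\item[(3)] We also use the equivariant reductions of Zhang \cite{Zh}, and the theorems of Campana \cite{Ca} and Fujiki \cite{Fu2} on cycle spaces in their model-theoretic form. The latter is recalled in \ref{model}.
\end{itemize}
\end{remark}

The covering families to which we apply Theorem \ref{ThB} come from the following result and from its extension to products, Proposition \ref{volume}.

\begin{theorem}\label{ThC}
Let $g$ be an automorphism of positive entropy of a non-projective irreducible hyperk\"ahler manifold $S$. Then some positive power of $g$ preserves the volume of every subvariety of $S$, for every K\"ahler class. In particular, every subvariety which is isolated in the cycle space is $g$-periodic.
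\end{theorem}

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Conventions.}
A {\it variety} is an irreducible reduced compact K\"ahler space. The words {\it closed}, {\it open} and {\it dense} refer to the analytic Zariski topology. The Barlet space of cycles of a variety has countably many irreducible components. They are compact and K\"ahler, and the volume is constant on each of them. Cycles of bounded volume lie in finitely many components. See \cite{Fu1}, \cite{BV}.

A {\it triple} $(X,f,x)$ consists of a variety $X$, an automorphism $f$, and a point whose forward orbit $x_n:=f^n(x)$ ($n\ge0$) is dense. The triple is {\it generic} if every proper closed subset contains $x_n$ for only finitely many $n$. Note that no $x_n$ lies in a proper closed $f$-periodic subset. A {\it morphism} of triples is an equivariant surjective holomorphic map which respects the marked points.
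\end{setup}

\begin{lemma}\label{formal}
\begin{itemize}
\item[(1)] If $(X,f,x)$ is a triple and $k\ge1$, then so is each $(X,f^k,x_j)$. The former is generic if and only if the latter is generic for $0\le j<k$.
\item[(2)] A pair $(X,f)$ satisfies DML if and only if every triple $(W,f^k|W,w)$ with $W\subset X$ and $k\ge1$ is generic.
\item[(3)] Let $(Y,g,y)$ be a triple and $\pi:(X,f)\to(Y,g)$ an equivariant, generically finite, surjective holomorphic map of varieties. For every $x\in\pi^{-1}(y)$, $(X,f,x)$ is a triple, and it is generic if and only if $(Y,g,y)$ is.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The closures of the $k$ suborbits cover $X$ and have the same dimension.

(2) Let $W_0$ be the closure of a forward orbit. Then $f(W_0)=W_0$ by noetherianity, and $f$ permutes the $k$ components of $W_0$ cyclically. The orbit avoids the intersections of distinct components, so each of its points has a dense $f^k$-orbit in one component. This proves the `if' part. The converse follows from (1).

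(3) The closure of the orbit of $x$ maps onto $Y$, so it is $X$. Images and inverse images of proper closed subsets are proper.
\end{proof}

For the algebraic reduction, the next lemma is used in the proof of \cite[Theorem 3.2]{Zh}.

\begin{lemma}\label{regular}
Let $X$ be a variety, $f\in\Aut(X)$, and $\rho:X\dashrightarrow Y$ a dominant meromorphic map such that $\rho\circ f=g\circ\rho$ for a bimeromorphic self-map $g$ of $Y$. After replacing $X$ by an equivariant modification and $Y$ by a bimeromorphic model, $X$ and $Y$ are smooth varieties, $\rho$ is holomorphic, and $g\in\Aut(Y)$.
\end{lemma}

\begin{proof}
Send a general point of $Y$ to the closure of its fibre. This identifies $Y$ bimeromorphically with an $f$-invariant subvariety of the Barlet space of $X$. Now take equivariant resolutions of this subvariety and of the graph of $\rho$.
\end{proof}

\begin{setup}\label{model}
{\bf Facts from model theory.}
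We refer to \cite{Pi1} for stability theory and to \cite{Mo}, \cite{PS} for compact complex spaces. Regard these spaces as the sorts of a structure whose relations are the closed analytic subsets of their products. Its theory eliminates quantifiers and imaginaries, and every sort has finite Morley rank. We work in a sufficiently saturated and homogeneous elementary extension $\UU$. All standard points are definable, so $\dcl(\emptyset)$ is a model.

The type of a tuple $a$ is determined by its {\it locus}, the smallest closed analytic set containing it; $a$ is called a {\it generic point} of its locus. Two tuples are independent if and only if the locus of the pair is the product of their loci. We have $b\in\dcl(a)$ if and only if $b$ is the value at $a$ of a meromorphic map on the locus of $a$. The type $\stp(a/b)$ is {\it $Q$-internal} if $a\in\dcl(b,d,Q(\UU))$ for some $d$ independent of $a$ over $b$. With $\acl$ in place of $\dcl$, it is {\it almost $Q$-internal}.

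We use four facts. The first two hold in every totally transcendental theory.

(F1) {\it Stable embeddedness.} For every variety $Q$ and tuple $a$ there is a tuple $a_Q$ such that $\dcl(a_Q)=\dcl(a)\cap\dcl(Q(\UU))$. The type $\tp(a/a_Q)$ determines $\tp(a/Q(\UU))$. In particular, $a$ is independent of $Q(\UU)$ over $a_Q$.

(F2) {\it Binding groups} \cite[\S7.4]{Pi1}. If $\stp(a/b)$ is $Q$-internal, then $\tp(a/b,Q(\UU))$ is isolated.

(F3) {\it Trichotomy} (\cite{HZ}, \cite{PS}, \cite{Sc}). A minimal type is locally modular or non-orthogonal to $\PP^1$. If $\tp(e)$ is minimal, locally modular and non-trivial, then $e$ is interalgebraic with a generic point of a simple non-algebraic complex torus.

(F4) {\it Uniform canonical base property} (\cite{Pi2}, \cite{MP}, \cite{Ch}, based on \cite{Ca}, \cite{Fu2}). If $b=\Cb(\stp(a/b))$, then the type of $b$ over $\acl(a)\cap\acl(b)$ is almost $\PP^1$-internal.

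Since $\dcl(\emptyset)$ is a model, the parameter $d$ for a type over $\emptyset$ can be taken to be standard. Thus, if $\tp(e)$ is almost $Q$-internal, then $e\in\acl(Q(\UU))$.

Let $a$ be a generic point of a variety $X$, and let $X_Q$ be the locus of $a_Q$. We call $\rho:X\dashrightarrow X_Q$, $a\mapsto a_Q$, the {\it $Q$-reduction}. Its target is a meromorphic image of a subvariety of a power of $Q$. If $f\in\Aut(X)$, then $f(a)$ has the same type as $a$ and is interdefinable with it. Hence $f$ descends to a bimeromorphic self-map of $X_Q$, and Lemma \ref{regular} applies to $\rho$.
\end{setup}

A complex torus is {\it purely non-algebraic} if none of its non-zero subquotients is an abelian variety. This property passes to powers and subquotients. Every subvariety of such a torus is a translate of a subtorus; see \cite[\S10]{Ue}. We call $Q$ {\it basic} if it is $\PP^1$ or a purely non-algebraic torus.

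\begin{lemma}\label{basic}
Let $Q$ be basic, and let the variety $Y$ be a meromorphic image of a subvariety of a power of $Q$. Then every triple $(Y,g,y)$ is generic.
\end{lemma}

\begin{proof}
If $Q=\PP^1$, an equivariant resolution of $Y$ is K\"ahler and Moishezon, hence projective. Apply \cite{BGT} and Lemma \ref{formal}.

Otherwise there is a dominant meromorphic map $A\dashrightarrow Y$ from a purely non-algebraic torus. As $A$ has only countably many subtori, the components of the general fibre are translates of a single subtorus. Dividing by it, we may assume that the map is generically finite, of degree $d$ say. Its Galois closure is a subvariety of $A^d$, so it is again a purely non-algebraic torus. Thus $Y$ is bimeromorphic to $\C^m/\Gamma$, where $\Gamma$ is a group of affine maps whose translation subgroup $\Lambda$ is a lattice of finite index. We may take $A=\C^m/\Lambda$.

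Pull back the graph of $g$ to $A\times A$. A component which dominates both factors is a translate of a subtorus, finite over both. So it is the image of the graph of an affine automorphism $\varphi$ of $\C^m$. For $\gamma\in\Gamma$ we have $\varphi\gamma\varphi^{-1}(v)\in\Gamma v$ for general $v$, whence $\varphi\gamma\varphi^{-1}\in\Gamma$. The same holds for $\varphi^{-1}$. So $\varphi$ normalizes $\Gamma$ and $\Lambda$, and descends to an automorphism of $A$ lifting $g$. By Lemma \ref{formal} (3), applied to the graph of $A\dashrightarrow Y$, we may assume that $Y=A$.

Let $c+K$ be a translate of a subtorus, and let $\chi$ be the characteristic polynomial of the linear part of $g$ on $\Lambda$. The images of $y_n-c$ in $A/K$ satisfy the monic integral recurrence given by $(t-1)\chi(t)$. In particular they lie in a finitely generated abelian group. The Skolem--Mahler--Lech theorem shows that $(A,g)$ satisfies DML.
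\end{proof}

\begin{proposition}\label{ascent}
Let $\pi:(X,f,x)\to(Y,g,y)$ be a morphism of triples, and let $a$ be a generic point of $X$. Suppose that $\stp(a/\pi(a))$ is $Q$-internal for a basic $Q$. If $(Y,g,y)$ is generic, then so is $(X,f,x)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{formal} and \ref{regular}, we may assume that the $Q$-reduction $\rho:X\to X_Q$ is a morphism of triples. Let $Y'\subset Y\times X_Q$ be the image of $\psi:=(\pi,\rho)$. Put $b=\pi(a)$, so that $\psi(a)=(b,a_Q)$.

Suppose that a subvariety $Z\ne X$ contains $x_n$ for infinitely many $n$. Then $Z$ dominates $Y$ by assumption, and it dominates $X_Q$ by Lemma \ref{basic}.

We claim that $Z$ dominates $Y'$. Choose a generic point $z$ of $Z$ with $\rho(z)=a_Q$. Since $b\in\dcl(a)$, we can write $b_Q=\varphi(b)=\varphi'(a_Q)$ with meromorphic maps $\varphi$ on $Y$ and $\varphi'$ on $X_Q$. These maps are holomorphic at the generic points $\pi(z)$ and $\rho(z)$. So the identity $\varphi\pi=\varphi'\rho$ gives $\varphi(\pi(z))=b_Q$. Hence $\pi(z)$ and $b$ have the same type over $b_Q$. By (F1) they have the same type over $Q(\UU)$, and so over $a_Q$. Thus $\psi(z)$ is a generic point of $Y'$, as claimed.

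By (F1) and since $b\in\dcl(a)$, the type $\tp(a/b,a_Q)$ determines $\tp(a/b,Q(\UU))$. By (F2) it is therefore isolated, say by the formula $\theta(v,\psi(a))$. The set of $v\in X$ satisfying $\theta(v,\psi(v))$ contains a dense open subset $U$. If a subvariety dominates $Y'$ and meets $U$, it has a generic point $v$ with $\psi(v)=\psi(a)$. This $v$ has the same type as $a$, so the subvariety is $X$.

All $f^m(Z)$, $m\in\Z$, dominate $Y'$, and hence lie in $X\setminus U$. The closure of their union is a proper $f$-invariant subset containing some $x_n$. This is impossible.
\end{proof}

\begin{lemma}\label{Moishezon}
Let $\pi:X\to Y$ be a surjective holomorphic map of varieties such that the components of its general fibres are Moishezon. If $a$ is a generic point of $X$, then $\stp(a/\pi(a))$ is $\PP^1$-internal.
\end{lemma}

\begin{proof}
This is a known consequence of the compactness of cycle spaces (cf.\ \cite{Mo}). After normalization and Stein factorization, the general fibre is irreducible. Each general fibre maps bimeromorphically onto a subvariety of some $\PP^N$. The graphs of such maps form a countable union of constructible subsets of the Barlet spaces of the $X\times\PP^N$. By Baire's theorem, one irreducible family of graphs dominates $Y$. Take a generic point $d$ of this family lying over $\pi(a)$ and independent of $a$ over $\pi(a)$. Then $a$ is definable from $d$ and its own image in $\PP^N(\UU)$.
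\end{proof}

We turn to hyperk\"ahler manifolds. Here a {\it Salem polynomial} is an irreducible monic integral polynomial with two real roots $\lambda>1$ and $\lambda^{-1}$, whose other roots are non-real of modulus one. Case (2) below is due to McMullen \cite{Mc} for K3 surfaces and to Oguiso \cite{Og} in general.

\begin{lemma}\label{HK}
Let $S$ be a non-projective irreducible hyperk\"ahler manifold with symplectic form $\sigma$, and let $g\in\Aut(S)$. After replacing $g$ by a positive power, one of the following holds.
\begin{itemize}
\item[(1)] $g=\id$.
\item[(2)] $g$ has positive entropy, and there is a $g$-stable decomposition $H^2(S,\Q)=V\oplus N$, where $N$ is of type $(1,1)$ and $g^*|N=\id$. If $g^*\sigma=\delta\sigma$, then the characteristic polynomial of $g^*|V$ is a Salem polynomial having $\delta$ as a non-real root.
\item[(3)] $g$ has zero entropy, and there is a $g$-equivariant holomorphic map from $S$ onto a projective variety, all of whose fibres have Moishezon components.
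\end{itemize}
\end{lemma}

\begin{proof}
The Beauville--Bogomolov form $q$ is positive definite on the real plane given by $\sigma$, and has signature $(1,b_2-3)$ on $H^{1,1}(S,\R)$. Since $S$ is not projective, no rational $(1,1)$-class has positive square \cite{Hu}.

Suppose that $g^*|H^2$ has an eigenvalue off the unit circle; this is equivalent to positive entropy. There are then exactly two such eigenvalues $\lambda^{\pm1}$, and both are simple. They are conjugate, as $\lambda$ is a unit. Let $V$ be the kernel of the minimal polynomial of $\lambda$ evaluated at $g^*$. It is a rational sub-Hodge structure, and $V_\R$ contains a $(1,1)$-class of positive square. So $V$ is not purely of type $(1,1)$, that is, $\sigma\in V_\C$. Then $N=V^\perp$ is negative definite and of type $(1,1)$, and $g^*|N$ has finite order. This is (2).

Otherwise we may assume that $g^*|H^2$ is unipotent. If it is trivial, then $g$ has finite order \cite[\S9]{Hu}. If not, the image of $(g^*-1)^2$ is a rational isotropic line. It contains the non-zero nef class $\lim n^{-2}(g^n)^*\omega$, where $\omega$ is a K\"ahler class. So there is a $g$-invariant nef line bundle $L$ with $c_1(L)\ne0$ and $q(L)=0$.

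The main theorem of \cite{OAI} includes the following statement. If $K_X$ is pseudo-effective on a compact K\"ahler manifold $X$, and the line bundles $L$ and $K_X+L$ are nef, then $c_1(K_X+L)$ is the class of a semiample $\Q$-line bundle. As $K_S$ is trivial and $S$ is simply connected, our $L$ is semiample. It defines a $g$-equivariant fibration onto a projective variety of dimension strictly between $0$ and $\dim S$.

By Matsushita \cite{Ma}, $\sigma$ pulls back to zero on a resolution $F$ of any component of any fibre. So the image of $H^2(S,\Q)$ in $H^2(F,\Q)$ is of type $(1,1)$. This image contains classes arbitrarily close to the pullback of $\omega$, which is big. Hence $F$ carries a big line bundle and is Moishezon. This is (3).
\end{proof}

\begin{setup}\label{product}
Let $(S_i,g_i)$, $1\le i\le r$, be as in Lemma \ref{HK} (2), with data $V_i$, $N_i$, $\delta_i$. We set
$$M=S_1\times\dots\times S_r,\qquad G=\langle g_1\rangle\times\dots\times\langle g_r\rangle\subset\Aut(M).$$
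\end{setup}

The proof of the next proposition takes Galois conjugates of the Hodge condition on the class of a subvariety. It is related to Zarhin's computation of Hodge groups \cite{Za} and to Verbitsky's theorem on trianalytic subvarieties \cite{Ve}.

\begin{proposition}\label{volume}
There is $u=(u_1,\dots,u_r)\in G$ with $u_1\ne\id$ such that
$$\int_Z(u^*\omega)^{\dim Z}=\int_Z\omega^{\dim Z}$$
for every subvariety $Z\subset M$ and every $\omega\in H^2(M,\C)$.
\end{proposition}

\begin{proof}
Let $F\subset\C$ be a finite Galois extension of $\Q$ containing all $\delta_i$. Put $\Gamma=\Gal(F/\Q)$, and let $c\in\Gamma$ be complex conjugation. Write $\lambda_i>1$ for the largest conjugate of $\delta_i$, and set
$$K_i=\Q(\delta_i+\delta_i^{-1}),\qquad R_i=\{\gamma\in\Gamma\ ;\ \gamma\delta_i\in\R\}.$$
Then $R_i$ is the set of $\gamma$ taking $\delta_i+\delta_i^{-1}$ to $\lambda_i+\lambda_i^{-1}$. So it is a left coset of $\Gal(F/K_i)$, and it determines $K_i$. Put $E=\Q(\delta_1)$ and
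$$I=\{i\ ;\ R_i=R_1\},\qquad J=\{i\in I\ ;\ \Q(\delta_i)=E\}.$$

Consider the group generated by the units $\delta_i$, $i\in J$. Its elements have modulus one under every non-real embedding of $E$, and their images under the two real embeddings are positive and inverse to each other. There are only finitely many integers of $E$ with bounded conjugates. So a real embedding maps this group onto a discrete subgroup of $\R_{>0}$, and the group is cyclic. Choose non-zero integers $a_i$ ($i\in J$) such that all $\delta_i^{a_i}$ are equal to one number $\delta$. Define $u_i=g_i^{a_i}$ for $i\in J$, and $u_i=\id$ otherwise.

Take a basis of $H^2(M,F)$ consisting of a rational basis of $\bigoplus N_i$ and of eigenvectors $v_{i,\alpha}\in V_i\otimes F$, where $\alpha$ runs through the conjugates of $\delta_i$. The vector $v_{i,\delta_i}$ has type $(2,0)$ and $v_{i,\delta_i^{-1}}$ has type $(0,2)$. All other basis vectors have type $(1,1)$. Let $\mu$ be a monomial of degree $\dim Z$ in this basis with $\int_Z\mu\ne0$. It suffices to prove that $u^*\mu=\mu$.

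Let $m_i(\alpha)$ be the exponent of $v_{i,\alpha}$ in $\mu$. Define functions on $\Gamma$ by
$$w_i(\gamma)=m_i(\gamma\delta_i)-m_i(\gamma\delta_i^{-1}).$$
The class of $Z$ is rational, so $\int_Z\gamma^{-1}(\mu)\ne0$ for all $\gamma\in\Gamma$. Hence $\gamma^{-1}(\mu)$ has equally many factors of types $(2,0)$ and $(0,2)$. This says that
$$\sum_{i=1}^r w_i=0 .$$

If $\eta\in\Gamma$ satisfies $\eta\delta_i=\delta_i^{\pm1}$, then $w_i(\gamma\eta)=\pm w_i(\gamma)$. So if $\eta$ fixes or inverts each $\delta_i$ occurring in a vanishing sum of the $w_i$, the two subsums with constant sign vanish separately.

Apply this to $\eta=\gamma^{-1}c\gamma$ for all $\gamma\in\Gamma$. This element fixes $\delta_i$ if $\gamma\in R_i$ and inverts it otherwise. We obtain $\sum_{i\in I}w_i=0$. Next apply it to all $\eta\in\Gal(F/K_1)$, noting that $K_i=K_1$ for $i\in I$. We obtain $\sum_{i\in J}w_i=0$.

For an embedding $\tau:E\to\C$, put $m(\tau)=\sum_{i\in J}m_i(\tau\delta_i)$. Let $\iota$ be the involution of $E$ over $K_1$. It inverts $\delta$ and all $\delta_i$ with $i\in J$. The last identity says that $m(\tau\iota)=m(\tau)$. The eigenvalue of $u^*$ on $\mu$ is $\prod_\tau\tau(\delta)^{m(\tau)}$, in which the factors for $\tau$ and $\tau\iota$ cancel. Proposition \ref{volume} is proved.
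\end{proof}

\section{Proofs of Theorems \ref{ThA}, \ref{ThB} and \ref{ThC}}

Theorem \ref{ThA} will be deduced from the following two results. The first deals with projective fibres and with tori, and the second with the remaining hyperk\"ahler factors.

\begin{theorem}\label{ThD}
Let $\pi:(X,f)\to(Y,g)$ be an equivariant surjective holomorphic map of varieties with automorphisms, and suppose that $(Y,g)$ satisfies DML. Then $(X,f)$ satisfies DML in each of the following cases.
\begin{itemize}
\item[(1)] All components of all fibres of $\pi$ are Moishezon.
\item[(2)] $(X,f)=(Y\times T,\,g\times h)$, where $h$ is an affine automorphism of a complex torus $T$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{ThE}
With the notation of \ref{product}, $(M,f)$ satisfies DML for every $f\in G$.
\end{theorem}

\begin{setup}
{\bf Proof of Theorem \ref{ThB}}
\end{setup}

Let $\{Z_t\}_{t\in B}$ be the covering family, with $Z=Z_{t_0}$. Let $(a,b)$ be a generic point of the incidence variety in $X\times B$. Then $a$ is a generic point of $X$, and $a$ and $b$ are dependent. We claim that one of the following holds.
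\begin{itemize}
\item[(i)] $a_Q$ and $b$ are dependent, for some basic $Q$.
\item[(ii)] Some $e\in\acl(a)\cap\acl(b)$ has a trivial minimal type.
\end{itemize}

First observe that (i) holds if some $e\in\acl(b)\cap\acl(Q(\UU))$ is dependent with $a$. Indeed, $a$ is independent of $e$ over $a_Q$ by (F1), so $a_Q$ and $e$ must be dependent.

Let $b_1=\Cb(\stp(a/b))\in\acl(b)$. It is dependent with $a$. If $\acl(a)\cap\acl(b_1)=\acl(\emptyset)$, then $b_1\in\acl(\PP^1(\UU))$ by (F4), and (i) holds.

Otherwise $\acl(a)\cap\acl(b_1)$ contains a non-algebraic element. It then contains a non-algebraic $e$ whose type is almost internal to the conjugates of a minimal type $p$; see \cite[\S7.4]{Pi1}. If $p$ is non-orthogonal to $\PP^1$, then $e\in\acl(\PP^1(\UU))$ and (i) holds. If $p$ is locally modular, then $\tp(e)$ is one-based. In that case the canonical base of a stationary extension of $\tp(e)$ of $U$-rank one less lies in $\acl(e)$ and has $U$-rank one. So we may assume that $\tp(e)$ is minimal and locally modular. If it is trivial, we have (ii). If not, (F3) gives (i) with $Q$ a simple non-algebraic torus. The claim is proved.

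Case (i). By Lemma \ref{regular}, there are an equivariant modification $\nu:X'\to X$ and an equivariant holomorphic $Q$-reduction $\rho:X'\to X_Q$. The map $\nu$ is an isomorphism over the orbit of $x$. The locus of $(b,a_Q)$ is a proper subvariety of $B\times X_Q$. Hence, for general $t$, the strict transform of $Z_t$ maps onto a proper subvariety $R_t\subset X_Q$, and these $R_t$ have constant dimension and volume.

Take general points $t_j$ converging to $t_0$. After passing to a subsequence, the $R_{t_j}$ converge to a cycle $R$ of dimension less than $\dim X_Q$. Every point of $Z$ is a limit of points of the $Z_{t_j}$, so $Z\subset\nu(\rho^{-1}(R))$. By Lemma \ref{basic}, the image of the orbit in $X_Q$ meets $R$ only finitely often. This settles Case (i).

Case (ii). Realizations of trivial minimal types which are pairwise non-interalgebraic are independent. So $\acl(a)$ contains at most $\dim X$ of them up to interalgebraicity. Choose an automorphism $s$ of $\UU$ with $s(a)=f(a)$. It preserves $\acl(a)$ and permutes these classes. Replacing $f$ by a power, as Lemma \ref{formal} (1) allows, we may assume that $s$ preserves $\acl(e)$.

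Replace $e$ by the interalgebraic element $\Cb(\stp(a/e))$. The locus of $(a,e)$ is then the incidence variety of a family of generically distinct irreducible subvarieties of $X$. So we may regard the locus $D$ of $e$ as a subvariety of the Barlet space of $X$. Write $L_d$ for the cycle given by $d\in D$. The generic member $L_e$ is the locus of $a$ over $\acl(e)$. Its image under $f$ is the locus of $s(a)$ over $\acl(e)=\acl(s(e))$, which is $L_{s(e)}$. Therefore $D$ is $f$-invariant.

Since $e\in\acl(a)$ is non-algebraic, we have $\dim L_d<\dim X$, and a general point of $X$ lies on only finitely many $L_d$. The points lying on infinitely many $L_d$ form a proper closed $f$-invariant subset. Thus $x$ lies on only finitely many $L_d$.

Since $e\in\acl(b)$, a general $Z_t$ is contained in some $L_d$. By compactness of $D$, we have $Z\subset L_{d_0}$ for some $d_0\in D$. Suppose that $x_n\in Z$ for infinitely many $n$. The corresponding cycles $f^{-n}(L_{d_0})$ all pass through $x$, so two of them coincide. Then $L_{d_0}$ is periodic and contains a point of the orbit, which is impossible. Theorem \ref{ThB} is proved.

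\begin{setup}
{\bf Proof of Theorem \ref{ThC}}
\end{setup}

The first assertion follows from Lemma \ref{HK} and Proposition \ref{volume} with $r=1$. The second follows because only finitely many isolated cycles have a given volume.

\begin{setup}
{\bf Proof of Theorem \ref{ThD}}
\end{setup}

Let $(W,f^k,w)$ be a triple with $W\subset X$. Its image in $Y$ is generic by Lemma \ref{formal} (2). In case (1), Lemma \ref{Moishezon} and Proposition \ref{ascent} show that $(W,f^k,w)$ is generic, as required.

In case (2) we use induction on $\dim T$. Choose a non-zero simple subtorus of $T$, and let $Q$ be the sum of all subtori isogenous to it. Then $Q$ is stable under the linear part of $h$. It is isogenous to a power of a simple torus, so it is either an abelian variety or purely non-algebraic. By induction, DML holds on $Y\times T/Q$. If $Q$ is an abelian variety, apply (1) to $Y\times T\to Y\times T/Q$.

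If $Q$ is purely non-algebraic, let $a$ be a generic point of $W$ and $b$ its image in $Y\times T/Q$. Any two realizations of $\stp(a/b)$ differ by an element of $Q(\UU)$. So this type is $Q$-internal, and Proposition \ref{ascent} applies. Theorem \ref{ThD} is proved.

\begin{setup}
{\bf Proof of Theorem \ref{ThE}}
\end{setup}

We use induction on $r$, the case $r=0$ being trivial. If an element of $G$ has trivial first component, each of its orbits lies in a slice $\{p\}\times S_2\times\dots\times S_r$. So it satisfies DML by induction. We may thus assume that $f=(f_1,\dots,f_r)$ has $f_1\ne\id$.

Suppose that DML fails. After replacing $f$ by a power, there are a triple $(W,f,x)$ in $M$ and a subvariety $Z\subsetneq W$ such that
$$\Sigma:=\{n\ge0\ ;\ x_n\in Z\}$$
is infinite. This situation persists when we replace $f$ by a positive power and $x$ by a suitable $x_j$. Take $u$ as in Proposition \ref{volume}. Passing to powers of $f$ and of $u^{\pm1}$, we may assume that $u_1=f_1$.

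Let $B$ be the closure of the set of pairs $(u^m(Z),u^m(W))$, $m\in\Z$, in the square of the Barlet space of $M$. By Proposition \ref{volume}, $B$ is compact. Replacing $u$ and $f$ by the same positive power, we may assume that $B$ is irreducible, as in the proof of Lemma \ref{formal} (2). Write $(Z_t,W_t)$ for the pair of cycles given by $t\in B$, and $t_0$ for the point $(Z,W)$. For every $t\in B$ we have
$$Z_t\subset W_t,\qquad f(W_t)=W_t. \eqno(*)$$
Indeed, these conditions are closed, and they hold on the dense $u$-orbit of $t_0$ because $f$ commutes with $u$.

Step 1: the cycles $Z_t$ cover $W$. Their union $C$ is a closed $u$-invariant subset of $M$. Put $f'=u^{-1}f$. For $n\in\Sigma$ we have $f'^n(x)=u^{-n}(x_n)\in C$. The first component of $f'$ is trivial, so $f'$ satisfies DML. Hence $f'^n(x)\in C$ for all $n$ in an infinite arithmetic progression. For these $n$ we also have $x_n=u^n(f'^n(x))\in C$. By Lemma \ref{formal} (1), $W\subset C$.

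Step 2: the cycles $Z_t$ with $W_t=W$ cover $W$. By Step 1, each $x_n$ lies on some $Z_t$. By $(*)$, the support of $W_t$ then contains the whole orbit, and hence $W$. The cycles $W_t$ and $W$ have the same dimension and volume, so they are equal. Thus the union of the $Z_t$ with $W_t=W$ is a closed subset of $W$ containing every $x_n$.

Step 3: $Z$ belongs to a covering family of $W$. Let $\beta:B\to B'$ be the map $t\mapsto W_t$ onto its image. Since $B$ is irreducible, monodromy permutes the components of a general fibre of $\beta$ transitively. So, over a dense open subset of $B'$, the dimension of $\bigcup_{t\in B_1}Z_t$ is the same for all components $B_1$ of a fibre. This open subset contains some $u^m(W)$. Applying $u^{-m}$, we get the same property for the fibre $\beta^{-1}(W)$.

By Step 2, the cycles $Z_t$ of one component of $\beta^{-1}(W)$ cover $W$. Hence so do those of a component through $t_0$. The general member of this family is reduced and irreducible, since $Z_{t_0}=Z$ is.

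Now Theorem \ref{ThB}, applied to $(W,f,x)$, shows that $\Sigma$ is finite. This contradiction proves Theorem \ref{ThE}.

\begin{setup}
{\bf Proof of Theorem \ref{ThA}}
\end{setup}

DML for $f$ is equivalent to DML for a positive power of $f$. It also descends along equivariant surjective holomorphic maps.

Assume first that $c_1(X)=0$. By the Beauville--Bogomolov decomposition, $X$ has a finite \'etale cover
$$\widetilde X=T\times P\times S_1\times\dots\times S_m .$$
Here $T$ is a complex torus, $P$ is simply connected and projective, and the $S_i$ are non-projective irreducible hyperk\"ahler manifolds. A power of $f$ lifts to $\widetilde X$, and a further power is a product of automorphisms of these factors; see \cite[\S3]{Bea}. We may assume that the automorphism of each $S_i$ is as in Lemma \ref{HK}, and that case (2) occurs exactly for $i\le r$.

By Theorem \ref{ThE}, DML holds on $M=S_1\times\dots\times S_r$. Factors in case (1) can be dropped, because each orbit lies in a slice. For the factors in case (3), let $S_j\to B_j$ be the fibration of Lemma \ref{HK}. Theorem \ref{ThD} (1) applies to both maps in
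$$M\times P\times\prod_j S_j\ \longrightarrow\ M\times P\times\prod_j B_j\ \longrightarrow\ M .$$
Theorem \ref{ThD} (2) then adds the factor $T$. So DML holds on $\widetilde X$, and hence on $X$.

Assume now that $-K_X$ is nef. By \cite{MWWZ}, there is a locally trivial holomorphic fibration $\pi:X\to Y$ onto a compact K\"ahler manifold with $c_1(Y)=0$, whose fibre is rationally connected and hence projective. As $Y$ is not uniruled, $f$ maps a very general fibre onto a fibre. By continuity it does so for all fibres, and it descends to an automorphism of $Y$. The first part of the proof and Theorem \ref{ThD} (1) now give Theorem \ref{ThA}.

\end{document}
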